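\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\Min}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\ch}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}

\title{Almost everywhere regularity for Legendrian area minimizers\\ modulo two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

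\begin{document}

\maketitle

\begin{abstract}
We show that a chain modulo $2$ or $3$ which minimizes area among Legendrian chains, in a contact manifold of any dimension $2n+1\geq 5$, is smooth outside a closed set of dimension strictly less than $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\xi)$ be a smooth contact manifold of dimension $2n+1$, with $n\geq2$, and let $g$ be a smooth metric on the contact distribution $\xi$. A submanifold is \emph{horizontal} if it is tangent to $\xi$, and \emph{Legendrian} if it also has dimension $n$. The Legendrian Plateau problem asks for a Legendrian submanifold of least area with a given boundary, or in a given homology class.

We consider the following weak formulation. The coefficient group is
$$G=\Z_2\quad\text{or}\quad G=\Z_3,$$
so that non-orientable surfaces, or triple junctions, are allowed. A rectifiable chain $T$ with coefficients in $G$ is horizontal if almost all its tangent planes lie in $\xi$. We write $\mu^g_T$ for its area measure. A horizontal $n$-cycle $T$ in an open set $U$ is \emph{minimizing} in $U$ if
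$$\mu^g_T(V)\leq\mu^g_{T+Z}(V)$$
for every open set $V\Subset U$ and every horizontal $n$-cycle $Z$ with compact support in $V$. It is \emph{locally minimizing} if this holds in a neighborhood of each point. The singular set $\Sing T$ is the closed set of points of $\spt T$ near which $\spt T$ is not a smooth embedded Legendrian submanifold.

The subject was opened by Schoen and Wolfson \cite{SW99,SW01}, with the aim of finding minimal Lagrangian submanifolds by a variational method. For $n=2$ they proved that minimizing maps have only isolated singularities, and Pigati and Rivi\`ere \cite{PR} have since developed a theory of critical points. Both works rest on a monotonicity formula. Its extension to higher dimensions was announced in \cite{SW99}, but Orriols \cite{Orr} found a counterexample. In the same paper he proved an $\varepsilon$-regularity theorem for minimizing Legendrian integral currents, and deduced that their regular set is open and dense. This leaves open the size of the singular set. For $n\geq3$ we know of no formulation of the problem in which it has been shown to have measure zero.

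We obtain this, together with a dimension bound, for the two groups above.

\begin{theorem}\label{main}
Let $T$ be a locally minimizing horizontal $n$-cycle with coefficients in $G$, in an open subset of $M$. Then $\HH^n(\Sing T)=0$. More precisely, each point has a neighborhood in which $\Sing T$ has upper Minkowski dimension at most $n-\beta$. The number $\beta>0$ depends only on $n$ and on the ellipticity of $g$ in a Darboux chart.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $S$ be a compactly supported horizontal $(n-1)$-cycle of finite mass in the Heisenberg group $\He^n$. Then $S$ bounds a compactly supported horizontal chain of least area. Away from $\spt S$, any such chain is a real-analytic Legendrian submanifold outside a closed set of Hausdorff dimension at most $n-\beta(n)$.
\item If $M$ is closed, every class in $H_n(M;G)$ has a horizontal representative of least area. Any such representative is a smooth Legendrian submanifold outside a closed set of Hausdorff dimension at most $n-\beta$, where $\beta>0$ depends only on $(M,\xi,g)$.
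\end{enumerate}
\end{corollary}

No compatibility between $g$ and the contact structure is assumed. Without the Legendrian constraint, bounds on the singular set come from monotonicity and dimension reduction \cite{Fed70}. Here we show instead that the singular set is porous in the support, which is how David \cite{Dav} and Rigot \cite{Rig} bounded the singular set of Mumford--Shah minimizers.

Porosity requires an $\varepsilon$-regularity criterion that is met in a ball of comparable size inside every ball. Two facts provide it. Since $G$ is finite, minimizers satisfy a universal upper density bound at small scales (Lemma~\ref{density}). Since the nonzero elements of $G$ are $\pm1$, small tilt alone forces a single sheet (Lemma~\ref{flat}).

The theorem of \cite{Orr} concerns integral currents and does not apply to our chains, so we prove the criterion in full. We follow the scheme of \cite{Orr}, which goes back to Almgren \cite{Alm}: a height bound, an approximation by a Legendrian graph, and a comparison with a linear equation of order four. The last step is done by compactness, in the manner of De Lellis and Spadaro \cite{DS}. The filling inequalities of Young \cite{You} and Basso, Wenger and Young \cite{BWY} are stated for integer coefficients, and an appendix adapts their method to $G$.

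We do not settle the case of integer coefficients, where flat points of higher multiplicity may occur. Our value of $\beta$ is not explicit. For $G=\Z_3$ it cannot exceed $1$. Indeed, three Lagrangian half-planes meeting at $120^\circ$ along a copy of $\R^{n-1}$ minimize area modulo $3$ in $\R^{2n}$, and they lift to a minimizer in $\He^n$.

\section{Preliminaries}

\subsection*{The Heisenberg group}

By the Darboux theorem we may work in $\He^n=\R^n\times\R^n\times\R$, with
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+y\cdot x'),\qquad \xi=\ker\theta,\qquad\theta=dz-y\cdot dx.$$
The left-invariant frame $\partial_{x_i}+y_i\partial_z$, $\partial_{y_i}$ identifies each contact plane with $\R^{2n}$. Hausdorff measures and masses $\MM$ refer to the Riemannian metric $dx^2+dy^2+\theta^2$. The dilations are $\delta_r(x,y,z)=(rx,ry,r^2z)$.

Balls $B(p,r)$, and $B_r=B(0,r)$, are taken for the Kor\'anyi distance $d(p,q)=\|p^{-1}q\|$, where
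$$\|(x,y,z)\|^4=(|x|^2+|y|^2)^2+16(z-\tfrac12x\cdot y)^2 .$$
This gauge is comparable to $|x|+|y|+|z|^{1/2}$. It is smooth away from $0$, and its horizontal gradient has norm at most $1$. The Riemannian distance is bounded by a constant times $d$. The group $U(n)$ acts by automorphisms preserving $\theta$ and $d$, which we call rotations. It is transitive on the Lagrangian planes of $\R^{2n}$.

We write $\Pi_0$ both for the plane $\{y=0\}\subset\R^{2n}$ and for the subgroup $\{y=z=0\}$. We set $\pi(x,y,z)=x$ and $D_r=\{x\in\R^n:|x|<r\}$. For $f\in C^{1,1}(\R^n)$, the jet
$$jf(x)=(x,Df(x),f(x))$$
parametrizes a horizontal graph, whose tangent plane is almost everywhere the graph of $D^2f$.

\subsection*{Chains}

A chain is a flat chain with coefficients in $G$ and locally finite mass. Such a chain $T$ is rectifiable \cite{Fle}. Its mass measure $\mu_T$ is the Hausdorff measure restricted to a rectifiable set, with tangent planes $\tau=\tau_p$. We use the compactness and constancy theorems, slicing, the homotopy formula and the lower semicontinuity of mass; see \cite{Fle} and \cite[4.2.26]{Fed}.

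Let $T$ be a horizontal cycle and let $\zeta$ be $|x|$ or $d(p,\cdot)$. For almost every $r$, the slice $\partial(T\res\{\zeta<r\})$ is horizontal and has mass at most $\frac{d}{dr}\mu_T(\{\zeta<r\})$.

A flat limit of horizontal chains with locally bounded masses is horizontal. Indeed, their masses for the metric $dx^2+dy^2+s^2\theta^2$ do not depend on $s$, so the mass of the limit stays bounded as $s\to\infty$.

The next lemma is proved in Appendix~\ref{app}. Distances are measured with $d$.

\begin{lemma}\label{fill}
Let $S$ be a compactly supported horizontal $(n-1)$-cycle of finite mass. In each of the following cases there is a horizontal chain $F$ with $\partial F=S$ and the stated properties, where $C=C(n)$.
\begin{enumerate}[label=(\roman*)]
\item $\MM(F)\leq C\MM(S)^{n/(n-1)}$, and $\spt F$ lies within $C\MM(S)^{1/(n-1)}$ of $\spt S$.
\item Suppose that $S=\partial R$ for a compactly supported chain $R$, not necessarily horizontal, and let $0<r\leq1$. Then $\MM(F)\leq Cr\MM(S)+Cr^{-1}\MM(R)$, and $\spt F$ lies within $Cr$ of $\spt R$.
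\item Suppose that $\spt S\subset B(p,\rho)$, and let $0<\varepsilon<1$. Then $\MM(F)\leq C\varepsilon\rho\,\MM(S)+C(n,\varepsilon)\rho^n$, and $\spt F\subset B(p,C\rho)$.
\end{enumerate}
\end{lemma}

\subsection*{Minimizers}

We fix $\Lambda\geq1$. From now on, $C$ and $c$ denote positive constants depending only on $n$ and $\Lambda$. For $0\leq\kappa\leq1$, a metric $g$ on $U\subset\He^n$ is \emph{$\kappa$-admissible} if, as a field of symmetric $2n\times2n$ matrices,
$$\Lambda^{-1}\leq g\leq\Lambda,\qquad|g(p)-g(q)|\leq\kappa\,d(p,q).$$
Minimality and admissibility are preserved by left translations and rotations. Rescaling by $\delta_{1/r}$ preserves minimality and replaces $\kappa$ by $\kappa r$. A smooth metric is thus admissible in a small Darboux chart, after rescaling.

We use minimality in the following form. If $A\Subset U$ and $F$ is a horizontal chain with compact support in $U$, then
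\begin{equation}\label{compare}
\partial F=\partial(T\res A)\quad\Longrightarrow\quad\mu_T^g(A)\leq\mu^g_F(U).
\end{equation}

\subsection*{The excess}

We identify planes of $\R^{2n}$ with their orthogonal projections. For an $n$-plane $\Pi$, we set
$$E(p,r,\Pi)=r^{-n}\int_{B(p,r)}|\tau-\Pi|^2\,d\mu_T,\qquad e(p,r)=\min_{\Pi\ \text{Lagrangian}}E(p,r,\Pi).$$

Let $\gamma$ be a constant admissible metric. We write $P(x,y,z)=x+By$ for the $\gamma$-orthogonal projection of $(x,y)$ onto $\Pi_0$, and $J(\tau)\in[0,1]$ for its $\gamma$-Jacobian on $\tau$. As $J$ is the product of the cosines of the principal angles,
\begin{equation}\label{J}
C^{-1}|\tau-\Pi_0|^2\leq1-J(\tau)\leq C|\tau-\Pi_0|^2 .
\end{equation}
For a symmetric $n\times n$ matrix $A$, let $a(A)$ be the $\gamma$-area element of its graph, and put
$$b(A)=a(0)\det(I+BA),\qquad W(A)=a(A)-b(A).$$
For small $A$ we have $J=b/a$ on the graph of $A$. The function $W$ is smooth in $(\gamma,A)$, so \eqref{J} gives $\lambda_0=\lambda_0(n,\Lambda)\in(0,1)$ such that, for $|A|\leq2\lambda_0$,
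\begin{equation}\label{W}
|BA|\leq\tfrac12,\qquad C^{-1}|A|^2\leq W(A)\leq C|A|^2,\qquad D^2W(A)\geq C^{-1}.
\end{equation}

\section{Ahlfors-regularity and compactness}

In this section we draw from the filling inequalities the estimates that replace the monotonicity formula.

\begin{lemma}\label{density}
There are $c_0,C_0>0$, depending on $n$ and $\Lambda$, with the following property. Let $T$ be minimizing in $U$ for an admissible metric. Then
\begin{equation}\label{lower}
\mu_T(B(p,r))\geq c_0r^n\qquad\text{if }p\in\spt T\text{ and }B(p,r)\subset U.
\end{equation}
Moreover, each point of $U$ has a neighborhood in which all balls satisfy
\begin{equation}\label{upper}
\mu_T(B(p,r))\leq C_0r^n .
\end{equation}
\end{lemma}

\begin{proof}
Put $m(\rho)=\mu_T(B(p,\rho))$. For \eqref{lower} we may assume $m(r)\leq r^n$. Consider almost any $\rho<r/2$. If $m'(\rho)\leq cr^{n-1}$ with $c$ small, then the filling of the slice given by Lemma~\ref{fill}(i) has compact support in $B(p,r)$, and \eqref{compare} yields $m\leq C(m')^{n/(n-1)}$. Otherwise $m'\geq cr^{n-1}\geq cm^{(n-1)/n}$. In both cases $(m^{1/n})'\geq c$, and \eqref{lower} follows by integration.

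Now let $B(p,CR)\Subset U$. Lemma~\ref{fill}(iii), with a small fixed $\varepsilon$, gives
$$m(\rho)\leq\frac{\rho\,m'(\rho)}{n+1}+C\rho^n\qquad\text{for a.e.\ }\rho<R .$$
Thus $(\rho^{-n-1}m)'\geq-C\rho^{-2}$. Since $m$ is nondecreasing, we can integrate and obtain
$$m(r)\leq(r/R)^{n+1}m(R)+Cr^n .$$
For small $r$ the first term is at most $r^n$, locally uniformly in $p$.
\end{proof}

Since $B(p,r)$ lies in a Riemannian ball of radius $Cr$, the bound \eqref{lower} implies $\HH^n\res\spt T\leq C\mu_T$. Hence
\begin{equation}\label{support}
\mu_T=\HH^n\res\spt T .
\end{equation}

\begin{definition}
We denote by $\Min(U,\kappa)$ the set of pairs $(T,g)$ such that $g$ is $\kappa$-admissible, $T$ is minimizing in $U$, and \eqref{upper} holds for all balls contained in $U$.
\end{definition}

\begin{lemma}\label{compact}
Let $U_k$ be open sets increasing to $U$, and let $(T_k,g_k)\in\Min(U_k,\kappa_k)$ with $\kappa_k\to\kappa$. Along a subsequence, $g_k\to g$ locally uniformly and $T_k\to T$ locally in the flat topology, with $(T,g)\in\Min(U,\kappa)$. Moreover $\mu^{g_k}_{T_k}\rightharpoonup\mu^g_T$, and $\spt T_k\to\spt T$ in the sense of Kuratowski.
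\end{lemma}

\begin{proof}
We extract limits $g$, $T$ and $\mu$ of the metrics, the chains and the area measures. The cycle $T$ is horizontal. By lower semicontinuity it satisfies \eqref{upper}, and $\mu\geq\mu^g_T$.

Let $V\Subset U$ be a generic sublevel set of a smooth exhaustion function of $U$. Near $\overline V$ we write $T-T_k=A_k+\partial B_k$ with $\MM(A_k)+\MM(B_k)\to0$. By slicing and Fatou's lemma, along a further subsequence, the horizontal cycles
$$S_k=\partial\big((T-T_k)\res V\big)$$
have bounded masses, and the slices of $B_k$ by $\partial V$ have masses tending to $0$. Combining these slices with $A_k\res V$, we get $S_k=\partial R_k$ with $\spt R_k\subset\overline V$ and $\MM(R_k)\to0$. Lemma~\ref{fill}(ii), with $r=\MM(R_k)^{1/2}$, provides horizontal fillings $F_k$ of $S_k$. They are supported close to $\overline V$, and $\MM(F_k)\to0$.

Let $Z$ be a horizontal cycle with compact support in $V$. The chain $(T+Z)\res V-F_k$ has the same boundary as $T_k\res V$, so \eqref{compare} gives
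$$\mu^g_T(V)\leq\mu(V)\leq\mu^g_{T+Z}(V).$$
Thus $T$ is minimizing, and the choice $Z=0$ shows that $\mu=\mu_T^g$. The convergence of the supports follows from \eqref{lower}.
\end{proof}

\section{Control of the height by the tilt}

We now prove that a minimizer with small tilt is close to one Legendrian plane. No bound on its multiplicity is assumed.

\begin{lemma}\label{flat}
Let $(T_k,g_k)\in\Min(B_{R_k},\kappa_k)$, with $0\in\spt T_k$, $R_k\to\infty$ and $\kappa_k\to0$. Let $\Pi\subset\R^{2n}$ be an $n$-plane such that $E_{T_k}(0,R,\Pi)\to0$ for every $R$. Then $\Pi$ is Lagrangian. After a rotation taking $\Pi$ to $\Pi_0$, every limit given by Lemma~\ref{compact} is $\pm\ch{\Pi_0}$.
\end{lemma}

\begin{proof}
Let $(T,g)\in\Min(\He^n,0)$ be a limit. The metric $g$ is constant and $0\in\spt T$.

\medskip
\noindent\emph{Step 1. Invariance.}
Fix $v\in\Pi$ and $s>0$. Let $\phi_t(p)=p\exp(tv)$ be the flow of the left-invariant field $v$. This flow preserves $v$. Hence the $(n+1)$-chain swept out by $T_k\res B_R$ for $0\leq t\leq s$ has mass at most
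$$C(R,s,v)\int_{B_R}\operatorname{dist}(v,\tau)\,d\mu_{T_k},$$
which tends to $0$. As $R$ is arbitrary, the homotopy formula gives $(\phi_s)_\#T=T$. So $\spt T$ is a union of left cosets of the subgroup generated by $\exp\Pi$.

If $\Pi$ were not Lagrangian, this subgroup would contain the center and have dimension $n+1$. This is impossible, because $\spt T$ has locally finite $\HH^n$ measure. We may therefore assume that $\Pi=\Pi_0$.

\medskip
\noindent\emph{Step 2. There is only one sheet.}
The cosets of $\Pi_0$ are the sets $\{(x,y_0,z_0+y_0\cdot x):x\in\R^n\}$. The image of each of them under $\delta_{1/\rho}$ converges smoothly to $\Pi_0$ as $\rho\to\infty$. Suppose that $\spt T$ contains two distinct cosets. By \eqref{support}, any limit of the area measures of $(\delta_{1/\rho})_\#T$ is then at least twice the area measure of $\Pi_0$. But by Lemma~\ref{compact} such a limit is the area measure of a rectifiable set, counted once. This is a contradiction.

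Hence $\spt T=\Pi_0$, and the constancy theorem gives $T=\pm\ch{\Pi_0}$.
\end{proof}

\begin{corollary}\label{height}
For each $\lambda\in(0,1)$ there are $R_0\geq1$ and $\eta>0$, depending on $n$, $\Lambda$ and $\lambda$, with the following property. If $(T,g)\in\Min(B_{R_0},\eta)$, $0\in\spt T$ and $E(0,R_0,\Pi_0)\leq\eta$, then
$$|y|+|z|\leq\lambda\qquad\text{on }\spt T\cap B_1 .$$
\end{corollary}

\begin{proof}
Otherwise we take counterexamples with $R_0=k$ and $\eta=k^{-n-1}$. They satisfy the hypotheses of Lemma~\ref{flat}, so their supports converge to $\Pi_0$ along a subsequence, which is absurd.
\end{proof}

A converse will be needed for the porosity.

\begin{lemma}\label{converse}
Let $(T_k,g_k)\in\Min(B_4,\kappa_k)$ with $\kappa_k\to0$, and suppose that $T_k\to\pm\ch{\Pi_0}$. Then $E_{T_k}(0,1,\Pi_0)\to0$.
\end{lemma}

\begin{proof}
We may pass to a subsequence as in Lemma~\ref{compact}, with $g_k\to\gamma$ constant. Let $P$ and $J$ be associated with $\gamma$, and put $A=B_3\cap\{|P|<2\}$. The supports converge to $\Pi_0$. So for large $k$, the set $A$ contains $\spt T_k\cap B_1$, and $P_\#(T_k\res A)$ is a cycle in $D_2$. This cycle is a multiple of $\ch{D_2}$ and converges to $\pm\ch{D_2}$, so it is eventually equal to it. Therefore
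$$\int_A(1-J)\,d\mu^\gamma_{T_k}\leq\mu^\gamma_{T_k}(A)-a(0)|D_2| .$$
The right-hand side tends to $0$ by the convergence of the area measures, and we conclude with \eqref{J}.
\end{proof}

\section{Approximation by a Legendrian graph}

The height bound, applied at all scales, yields exactly the compatibility conditions of Whitney's extension theorem. We use that theorem in the following form (see for instance \cite{LG}). Suppose that $X\subset\He^n$ is a nonempty set such that, for all $p,q\in X$,
\begin{equation}\label{whitney}
|y_q-y_p|\leq K|x_q-x_p|,\qquad|z_q-z_p-y_p\cdot(x_q-x_p)|\leq K|x_q-x_p|^2 .
\end{equation}
Then $X\subset jf(\R^n)$ for some $f\in C^{1,1}(\R^n)$ with $\|D^2f\|_\infty\leq C(n)K$.

\begin{lemma}\label{approx}
There are $L\geq100$ and $\varepsilon_0,\eta>0$, depending on $n$ and $\Lambda$, with the following property. Let $(T,g)\in\Min(B_L,\varepsilon_0)$, with $0\in\spt T$ and $E:=E(0,L,\Pi_0)\leq\varepsilon_0$. Put $T'=T\res(B_4\cap\{|x|<3\})$. Then $T'$ is a cycle in $\{|x|<3\}$ and, after possibly changing the sign of $T$, we have $\pi_\#T'=\ch{D_3}$.

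Moreover, there are a Borel set $\GG\subset\spt T\cap B_4$ and a function $f\in C^{1,1}(\R^n)$ such that, with $\Gamma=(jf)_\#\ch{D_3}$:
\begin{enumerate}[label=(\roman*)]
\item $\|D^2f\|_\infty\leq\lambda_0$, $jf(D_3)\subset B_{L/2}$ and $\GG\subset jf(\R^n)$;
\item each $p\in\GG$ is the only point of $\spt T\cap B_4$ above $\pi(p)$, and $T'\res\GG=\Gamma\res\GG$;
\item $\displaystyle\mu_T(B_4\setminus\GG)+|D_3\setminus\pi(\GG)|+\MM(T'-\Gamma)+\int_{D_3}|D^2f|^2\leq CE$;
\item $\GG$ contains each $p\in\spt T\cap B_4$ such that $E(p,\rho,\Pi_0)\leq\eta$ for all $\rho\leq L/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a small constant, depending on $n$ and $\Lambda$. Take $R_0$ and $\eta$ from Corollary~\ref{height}, and let $L\geq100R_0$. We define
$$\GG=\{p\in\spt T\cap B_4:\ E(p,\rho,\Pi_0)\leq\eta\ \text{ for all }\rho\leq16R_0\},$$
so that (iv) holds. The $5r$-covering lemma and \eqref{upper} give $\mu_T(B_4\setminus\GG)\leq CE$. By \eqref{lower}, the set $\GG\cap B_1$ has positive measure if $\varepsilon_0$ is small.

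Let $p\in\GG$ and $q\in\spt T\cap B_4$ be distinct, and put $\rho=2d(p,q)<16$. We have
$$p^{-1}q=(x',y',z')=\big(x_q-x_p,\ y_q-y_p,\ z_q-z_p-y_p\cdot(x_q-x_p)\big).$$
Corollary~\ref{height}, applied at the point $p$ and the scale $\rho$, gives $|y'|\leq\lambda\rho$ and $|z'|\leq\lambda\rho^2$. Since $\rho\leq C(|x'|+|y'|+|z'|^{1/2})$, we get $\rho\leq C|x'|$ for small $\lambda$. So \eqref{whitney} holds with $K=C\lambda$. This proves the first half of (ii), and provides $f$ with $\|D^2f\|_\infty\leq\lambda_0$. The graph of $jf$ meets $B_1$, so (i) holds once $L$ is large enough.

Next we apply Corollary~\ref{height} at the origin and the scale $5$. It gives $|y|+|z|\leq25\lambda$ on $\spt T\cap B_5$, and hence $|x|>3$ on $\spt T\cap\partial B_4$. Thus $T'$ is a cycle in $\{|x|<3\}$, and $\pi_\#T'$ is a multiple of $\ch{D_3}$. Above $\pi(\GG)$, the chain $T'$ is carried by $\GG$, on which $\pi$ is bi-Lipschitz. The multiple is therefore nonzero, and we may take it equal to $1$. It follows that $T'\res\GG=\Gamma\res\GG$.

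Almost every point of $D_3$ lies in $\pi(\spt T')$, so $|D_3\setminus\pi(\GG)|\leq\mu_T(B_4\setminus\GG)\leq CE$. This bounds $\MM(T'-\Gamma)$, and also the integral of $|D^2f|^2$ outside $\pi(\GG)$. Almost everywhere on $\GG$, the plane $\tau$ is the graph of $D^2f$, so $|D^2f|^2\leq C|\tau-\Pi_0|^2$ there. This completes (iii).
\end{proof}

\section{Decay of the excess}

This section contains the $\varepsilon$-regularity theorem. We begin with one step of the decay.

\begin{proposition}\label{decay}
There is $C_1=C_1(n,\Lambda)$ such that, for each $\vartheta\in(0,1/2)$, the following holds for some $\varepsilon>0$. Let $(T,g)\in\Min(B_L,\kappa)$ with $0\in\spt T$. If
$$E:=E(0,L,\Pi_0)\leq\varepsilon\qquad\text{and}\qquad\kappa\leq\varepsilon E,$$
then $e(0,\vartheta)\leq C_1\vartheta^2E$.
\end{proposition}

\begin{proof}
The case $E=0$ is trivial. It is enough to consider a sequence $(T_k,g_k)$ with $0<E_k\to0$ and $\kappa_k=o(E_k)$, and to prove that, along a subsequence,
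\begin{equation}\label{goal}
\limsup_{k\to\infty}E_k^{-1}e_{T_k}(0,\vartheta)\leq C\vartheta^2 .
\end{equation}

Let $T_k'$, $\GG_k$, $f_k$ and $\Gamma_k$ be given by Lemma~\ref{approx}. We may assume that $\gamma_k=g_k(0)$ converges. We write $\MM_k$, $P_k$, $J_k$, $a_k$, $b_k$, $W_k$ for the mass and the objects of Section~2 associated with $\gamma_k$, and $\mu_k$ for the $\gamma_k$-area measure of $T_k'$. On chains of bounded mass in $B_L$, the areas for $g_k$ and $\gamma_k$ differ by $O(\kappa_k)=o(E_k)$. By \eqref{W}, there is a quadratic form $Q$, comparable to $|A|^2$, such that
$$W_k(A)=(1+o(1))\,Q(A)\qquad\text{as }k\to\infty\text{ and }A\to0 .$$

Choose affine functions $l_k$ such that $u_k=E_k^{-1/2}(f_k-l_k)$ is bounded in $W^{2,2}(D_3)$. Then $f_k-l_k$ is bounded in $W^{2,\infty}$ and tends to $0$ in $W^{2,2}$, so it tends to $0$ in $C^1$. We may assume that $u_k\to u$ weakly in $W^{2,2}(D_3)$ and strongly in $W^{1,2}(D_3)$. We may also assume that, as measures on $D_3$,
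$$\nu_k:=E_k^{-1}\pi_\#\big((1-J_k)\mu_k\big)\rightharpoonup\nu,\qquad|D^2u_k|^2\,dx\rightharpoonup\sigma .$$

\medskip
\noindent\emph{Step 1. Lower bound.}
Put $K_k=\{x\in D_3\cap\pi(\GG_k):|D^2f_k(x)|\leq E_k^{1/4}\}$. Lemma~\ref{approx}(iii) gives $|D_3\setminus K_k|\to0$, so $\mathbf 1_{K_k}D^2u_k\rightharpoonup D^2u$ in $L^2$. By Lemma~\ref{approx}(ii),
\begin{equation}\label{onK}
\nu_k\res K_k=E_k^{-1}W_k(D^2f_k)\mathbf 1_{K_k}\,dx=(1+o(1))\,Q(D^2u_k)\mathbf 1_{K_k}\,dx .
\end{equation}
Hence $\nu\geq Q(D^2u)\,dx$.

\medskip
\noindent\emph{Step 2. Upper bound.}
Let $\rho<3$ satisfy $\sigma(\partial D_\rho)=0$, and let $h\in W^{2,2}(D_3)$ agree with $u$ outside $D_\rho$. We claim that
\begin{equation}\label{claim}
\nu(D_\rho)\leq\int_{D_\rho}Q(D^2h).
\end{equation}
Fix $\rho<\rho_1<\rho_2<3$, a function $\tilde h\in C^\infty(\R^n)$, and a cut-off $\chi\in C_c^\infty(D_{\rho_1})$ with $0\leq\chi\leq1$ and $\chi=1$ on $D_\rho$. We set
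$$w_k=l_k+E_k^{1/2}\big(\chi\tilde h+(1-\chi)u_k\big).$$
Then $w_k=f_k$ outside $D_{\rho_1}$ and $w_k-f_k\to0$ in $C^1$. Also $D^2w_k=(1-\chi)D^2f_k+o(1)$ uniformly, so $|D^2w_k|\leq2\lambda_0$ for large $k$.

The horizontal cycle $T_k'-\Gamma_k$ has mass at most $CE_k$. By slicing, there is $r_k\in(\rho_1,\rho_2)$ such that
$$S_k=\partial\big((T_k'-\Gamma_k)\res\{|x|<r_k\}\big)$$
is horizontal and has mass $O(E_k)$. Lemma~\ref{fill}(i) fills it by a horizontal chain $F_k$ of mass $O(E_k^{n/(n-1)})=o(E_k)$. The two chains
$$A_k=T_k'\res\{|x|<r_k\},\qquad A_k'=(jw_k)_\#\ch{D_{r_k}}+F_k$$
have the same boundary and compact support in $B_L$. By \eqref{compare},
\begin{equation}\label{up}
\MM_k(A_k)\leq\int_{D_{r_k}}a_k(D^2w_k)+o(E_k).
\end{equation}

On the other hand $(P_k)_\#A_k=(P_k)_\#A_k'$, since a compactly supported $n$-cycle of $\R^n$ vanishes. The map $P_k\circ jw_k$ is injective on $D_{r_k}$, by the first inequality of \eqref{W}. Therefore
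\begin{equation}\label{low}
\int_{\{|x|<r_k\}}J_k\,d\mu_k\geq\MM_k\big((P_k)_\#A_k'\big)\geq\int_{D_{r_k}}b_k(D^2w_k)-o(E_k).
\end{equation}
Subtracting \eqref{low} from \eqref{up}, we find
$$\nu_k(D_{r_k})\leq E_k^{-1}\int_{D_{r_k}}W_k(D^2w_k)+o(1).$$
In $D_\rho$ we have $D^2w_k=E_k^{1/2}D^2\tilde h$. In the annulus $N=D_{\rho_2}\setminus D_\rho$ we use $W_k(A)\leq C|A|^2$. In the limit,
$$\nu(D_\rho)\leq\int_{D_\rho}Q(D^2\tilde h)+C\sigma(\overline N)+C\int_N|D^2\tilde h|^2+C(\chi)\|\tilde h-u\|^2_{W^{1,2}(N)} .$$
We let $\tilde h\to h$ in $W^{2,2}(D_3)$, which removes the last term, and then $\rho_2\downarrow\rho$. This proves \eqref{claim}.

\medskip
\noindent\emph{Step 3. Conclusion.}
Step 1 and \eqref{claim} show that $\nu=Q(D^2u)\,dx$ and that $u$ is a local minimizer of $\int Q(D^2u)$. So $u$ solves an elliptic equation of order four with constant coefficients. As $\int_{D_3}|D^2u|^2\leq C$, interior estimates give
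$$|D^2u(x)-D^2u(0)|\leq C|x|\quad\text{in }D_1,\qquad|D^2u(0)|\leq C .$$
Moreover $\nu_k(D_2)\to\int_{D_2}Q(D^2u)$. In view of \eqref{onK}, this forces
$$\mathbf 1_{K_k}D^2u_k\to D^2u\ \text{ in }L^2(D_2),\qquad\nu_k(D_2\setminus K_k)\to0 .$$

Let $\Pi_k$ be the graph of the symmetric matrix $E_k^{1/2}D^2u(0)$. It is a Lagrangian plane. Above $K_k$ we have
$$|\tau-\Pi_k|^2\leq CE_k|D^2u_k-D^2u(0)|^2 .$$
Elsewhere \eqref{J} gives $|\tau-\Pi_k|^2\leq C(1-J_k)+CE_k$, and the part of $T_k'$ above $D_2\setminus K_k$ has mass tending to $0$. Since $B_\vartheta\subset B_4\cap\{|x|<\vartheta\}$, we conclude that
$$\limsup_{k\to\infty}E_k^{-1}E_{T_k}(0,\vartheta,\Pi_k)\leq C\vartheta^{-n}\int_{D_\vartheta}|D^2u-D^2u(0)|^2\leq C\vartheta^2 .$$
This is \eqref{goal}.
\end{proof}

\begin{theorem}\label{epsreg}
There are $\varepsilon_1,c_1\in(0,1/2)$, depending on $n$ and $\Lambda$, with the following property. Let $(T,g)\in\Min(B_1,\varepsilon_1)$, with $0\in\spt T$ and $e(0,1)\leq\varepsilon_1$. Then, after a rotation, $\spt T$ coincides in $B_{c_1}$ with the graph of $jf$ for some $f\in C^{2,1/4}$. The function $f$ is smooth if $g$ is smooth, and real-analytic if $g$ is real-analytic.
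\end{theorem}

\begin{proof}
Fix $\vartheta$ so small that $C_1\vartheta^2\leq s:=\vartheta/L$, and let $\varepsilon$ be given by Proposition~\ref{decay}. For $p\in\spt T$ and $B(p,r)\subset B_1$, we have
\begin{equation}\label{step}
e(p,r)\leq\varepsilon\quad\Longrightarrow\quad e(p,sr)\leq s\,e(p,r)+C\varepsilon_1r .
\end{equation}
Indeed, if $\varepsilon_1r/L\leq\varepsilon\,e(p,r)$, this is the proposition after a translation, a rotation and a dilation. Otherwise $e(p,sr)\leq s^{-n}e(p,r)\leq C\varepsilon_1r$.

Rotate so that $e(0,1)=E(0,1,\Pi_0)$. For $p\in\spt T\cap B_{1/2}$ we have $E(p,1/2,\Pi_0)\leq2^n\varepsilon_1$. If $\varepsilon_1$ is small we can iterate \eqref{step}, and we get $e(p,\rho)\leq C\varepsilon_1\rho^{1/2}$ for all $\rho\leq1/2$.

By \eqref{lower}, the optimal planes for two nested balls of comparable radii $\rho$ differ by at most $C\varepsilon_1^{1/2}\rho^{1/4}$. They therefore converge as $\rho\to0$ to planes $\Pi_p$, and
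$$E(p,\rho,\Pi_p)\leq C\varepsilon_1\rho^{1/2},\qquad|\Pi_p-\Pi_0|\leq C\varepsilon_1^{1/2},\qquad|\Pi_p-\Pi_q|\leq C\,d(p,q)^{1/4}.$$
In particular $\Pi_p=\tau_p$ almost everywhere, and $E(p,\rho,\Pi_0)\leq C\varepsilon_1$ for all $\rho\leq1/2$.

We now dilate by the factor $2L$ and apply Lemma~\ref{approx}. By (iv), $\GG=\spt T\cap B_4$, so $T'=\Gamma$. The matrix $D^2f(x)$ is almost everywhere the slope of $\Pi_{jf(x)}$, and $jf$ is Lipschitz for $d$. Hence $f\in C^{2,1/4}(D_3)$, and we can take $c_1=1/(2L)$.

Finally, $f$ is a critical point of $\int a(jf(x),D^2f)\,dx$, where $a(p,\cdot)$ is the area element for $g(p)$. We have $a=W+b$, and $b$ is affine along rank-one directions. So \eqref{W} gives
$$D_A^2a\,(\zeta\otimes\zeta,\zeta\otimes\zeta)\geq c|\zeta|^4\qquad\text{for }\zeta\in\R^n .$$
The Euler--Lagrange equation is thus an elliptic equation of order four in divergence form. Difference quotients and Schauder estimates show that its $C^{2,1/4}$ solutions are smooth (see also \cite{BCW} and \cite[Section 4]{Orr}). Analyticity follows from \cite{Mor}.
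\end{proof}

\section{Porosity of the singular set}

It remains to find many balls in which Theorem~\ref{epsreg} applies.

\begin{proposition}\label{porous}
There is $c_2=c_2(n,\Lambda)>0$ with the following property. If $(T,g)\in\Min(B_1,1)$ and $0\in\spt T$, then there are $q\in\spt T\cap B_{1/2}$ and $\rho\in[c_2,\varepsilon_1]$ such that $e(q,\rho)\leq\varepsilon_1$.
\end{proposition}

\begin{proof}
Suppose that $(T_k,g_k)$ is a counterexample for $c_2=1/k$. Let $(T,g)$ be a limit given by Lemma~\ref{compact}, so that $0\in\spt T$. By \eqref{lower} and \eqref{upper}, $\mu_T$ is locally doubling on $(\spt T,d)$, and the Lebesgue differentiation theorem holds \cite[Theorem 1.8]{Hei}. We can thus choose $q\in\spt T\cap B_{1/4}$ such that $E(q,r,\tau_q)\to0$ as $r\to0$.

Lemma~\ref{flat} applies to the rescalings of $T$ around $q$. After a rotation, there are radii $r_j\to0$ such that $(\delta_{1/r_j}\circ q^{-1})_\#T\to\pm\ch{\Pi_0}$. Choose $q_k\in\spt T_k$ with $q_k\to q$. A diagonal argument gives indices $k_j\geq1/r_j$ such that
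$$(\delta_{1/r_j}\circ q_{k_j}^{-1})_\#T_{k_j}\to\pm\ch{\Pi_0}.$$
By Lemma~\ref{converse}, the excess $e(q_{k_j},r_j)$ of $T_{k_j}$ tends to $0$. As $r_j\geq1/k_j$, this contradicts the choice of $T_{k_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We work in a Darboux chart centered at the given point. After a dilation, Lemma~\ref{density} allows us to assume that $(T,g)\in\Min(B_4,1)$ with $g$ smooth. Put
$$\Sigma=\Sing T\cap\overline B_1,\qquad\Sigma_t=\{p\in\spt T:d(p,\Sigma)<t\}\quad(0<t\leq1).$$
Let $p_1,\dots,p_N$ be a maximal $2t$-separated subset of $\Sigma$. The balls $B(p_i,t)$ are disjoint and the balls $B(p_i,3t)$ cover $\Sigma_t$. Hence
\begin{equation}\label{count}
c_0Nt^n\leq\mu_T(\Sigma_t)\leq C_0N(3t)^n .
\end{equation}

We apply Proposition~\ref{porous} in each $B(p_i,t)$, and then Theorem~\ref{epsreg}. With $c_3=c_1c_2/2$, this gives points $q_i\in\spt T\cap B(p_i,t/2)$ such that $B(q_i,2c_3t)$ does not meet $\Sigma$. The sets $\spt T\cap B(q_i,c_3t)$ are disjoint and contained in $\Sigma_t\setminus\Sigma_{c_3t}$. By \eqref{lower} and \eqref{count},
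$$\mu_T(\Sigma_t\setminus\Sigma_{c_3t})\geq c_0N(c_3t)^n\geq c\,\mu_T(\Sigma_t).$$
Thus $\mu_T(\Sigma_{c_3t})\leq(1-c)\mu_T(\Sigma_t)$. By iteration, there is $\beta=\beta(n,\Lambda)>0$ such that
$$\mu_T(\Sigma_t)\leq Ct^\beta\qquad\text{for }0<t\leq1 .$$
Using \eqref{count} again, we see that $\Sigma$ is covered by $Ct^{\beta-n}$ Kor\'anyi balls of radius $2t$. Each of them lies in a Riemannian ball of radius $Ct$, and the theorem follows.
\end{proof}

\section{Existence of minimizers}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the first statement, we minimize mass among horizontal chains with boundary $S$. This class is nonempty by Lemma~\ref{fill}(i). It is closed under local flat limits with bounded mass, so a minimizer $T$ exists. It is minimizing in $\He^n\setminus\spt S$. Since its mass is finite, \eqref{lower} shows that its support is bounded. Theorems~\ref{main} and~\ref{epsreg} apply with $\Lambda=1$.

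For the second statement, we first need one horizontal representative. Take a smooth triangulation of $M$ so fine that adjacent vertices are very close for the Carnot--Carath\'eodory distance. We define a map $\varphi$ on the $n$-skeleton, equal to the identity on the vertices, by induction on the dimension. On each simplex we extend $\varphi$ from the boundary by Theorem~\ref{WY}, in one of finitely many fixed Darboux charts. Each step multiplies the Lipschitz constant on a unit simplex by a fixed factor, so the images stay small and remain in the charts. The map $\varphi$ is horizontal and uniformly close to the inclusion, hence homotopic to it. It sends a simplicial representative of the class to a horizontal one.

Homology classes are closed under flat limits, so a representative of least area exists. It is locally minimizing, because a cycle supported in a small chart is a boundary. By compactness of $M$, Theorem~\ref{main} applies with a single value of $\Lambda$.
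\end{proof}

\appendix

\section{Horizontal fillings}\label{app}

We prove Lemma~\ref{fill} by the multiscale approximation method of \cite{You,BWY}. We rely on two known results.

\begin{theorem}[Wenger and Young \cite{WY}]\label{WY}
For $m\leq n$, every $K$-Lipschitz map from a subset of $\R^m$ to $(\He^n,d)$ extends to a $C(n)K$-Lipschitz map on $\R^m$.
\end{theorem}

Such a map is also Lipschitz for the Riemannian metric, and its differential is horizontal almost everywhere.

The second result is the deformation theorem, in a simplicial complex made of unit regular simplices, with bounded dimension and degree. Its proof by radial projections does not depend on the coefficients; see \cite{Fle} and \cite[Section 10.3]{Eps}. It has two parts.
\begin{itemize}
\item A compactly supported cycle $A$ can be written $A=P+\partial R$, with $P$ simplicial and $\MM(P)+\MM(R)\leq C\MM(A)$.
\item A compactly supported chain $A$ with simplicial boundary has the same boundary as a simplicial chain $Q$ with $\MM(Q)\leq C\MM(A)$.
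\end{itemize}
The chains $P$, $R$ and $Q$ lie in the smallest subcomplex containing $\spt A$.

\begin{proof}[Proof of Lemma~\ref{fill}]
Here $C$ depends only on $n$, and we put $m=\MM(S)$.

\medskip
\noindent\emph{Step 1. A complex containing all scales.}
For $j\geq0$, let $X_j$ be a maximal $2^{-j}$-separated subset of $\He^n$. Choose smooth functions $\chi_1,\chi_2\geq0$ such that $\chi_1=1$ on $[0,1]$, $\chi_1=0$ on $[2,\infty)$, and $\{\chi_2>0\}=(1/2,2)$. For $v=(j,a)$ with $a\in X_j$, we set
$$\chi_v(p,t)=\chi_1(2^jd(a,p))\,\chi_2(2^jt),\qquad(p,t)\in\He^n\times(0,1].$$
The sum of these functions is bounded from below. Let $\NN$ be the nerve of the cover by the sets $\{\chi_v>0\}$. It has bounded dimension and degree, because $(\He^n,d)$ is doubling. The normalized functions $\chi_v/\sum_w\chi_w$ define a map $\psi:\He^n\times(0,1]\to\NN$.

For $2^{-j-1}\leq t\leq2^{-j}$, the map $\psi$ takes values in the subcomplex spanned by the vertices of levels $j$ and $j+1$. Its derivatives along $\partial_t$ and along horizontal unit vectors are then at most $C2^j$. The map $\psi_j=\psi(\cdot,2^{-j})$ only involves vertices of level $j$, and $\psi_0$ is $C$-Lipschitz for the Riemannian metric.

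We define $\varphi(j,a)=a$ on the vertices. Using Theorem~\ref{WY}, we extend $\varphi$ inductively to the $n$-skeleton, so that it is $C2^{-j}$-Lipschitz for $d$ on each simplex with a vertex of level $j$. The images of simplicial $n$-chains under $\varphi$ are then horizontal. Each such simplex contributes a mass of at most $C2^{-jn}$.

On the simplices of higher dimension, we extend $\varphi$ by Kirszbraun's theorem as a map into $\R^{2n+1}$. Over a fixed bounded neighborhood of $\spt S$, its Euclidean Lipschitz constant at level $j$ is at most $C'2^{-j}$. The constant $C'$ may depend on this neighborhood, and it will only be used in a passage to the limit.

\medskip
\noindent\emph{Step 2. From $S$ to a simplicial cycle at scale one.}
As $S$ is horizontal, $S_j=(\psi_j)_\#S$ has mass at most $C2^{j(n-1)}m$. We write $S_j=P_j+\partial R_j$ with $P_j$ simplicial and
$$\MM(P_j)+\MM(R_j)\leq C2^{j(n-1)}m .$$
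The chain $\psi_\#(S\times[2^{-j-1},2^{-j}])$ has boundary $\pm(S_{j+1}-S_j)$ and mass at most $C2^{jn}2^{-j}m$. We combine it with $R_j$ and $R_{j+1}$ and apply the deformation theorem again. This gives a simplicial $n$-chain $Q_j$ with
$$\partial Q_j=P_{j+1}-P_j,\qquad\MM(Q_j)\leq C2^{j(n-1)}m .$$
Thus $\MM(\varphi_\#Q_j)\leq C2^{-j}m$. The sum $F_0=\sum_{j\geq0}\varphi_\#Q_j$ is a horizontal chain of mass at most $Cm$, supported within distance $C$ of $\spt S$.

We claim that $\varphi_\#P_j\to S$ in the flat topology. First, $\varphi_\#S_j-\varphi_\#P_j=\partial\varphi_\#R_j$, and $\MM(\varphi_\#R_j)\leq C'2^{-j}m$. Second, $\varphi\circ\psi_j$ moves the points of $\spt S$ by at most $C'2^{-j}$ and has bounded derivative along $S$. So $\varphi_\#S_j\to S$ by the homotopy formula. The claim follows, and therefore
$$\partial F_0=S-\varphi_\#P_0 .$$

\medskip
\noindent\emph{Step 3. Conclusion.}
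If $m$ is at most a small dimensional constant, then $P_0$ has less mass than one simplex, so $P_0=0$. A dilation reduces (i) to this case.

Now suppose that $S=\partial R$. Then $P_0=\partial((\psi_0)_\#R-R_0)$. So $P_0=\partial Q$ for a simplicial chain $Q$ of level $0$ with $\MM(Q)\leq C(\MM(R)+m)$. The chain $F=F_0+\varphi_\#Q$ is a horizontal filling of $S$, supported within distance $C$ of $\spt R$. This is (ii) for $r=1$. The general case follows by dilation, since $\delta_{1/r}$ multiplies the mass of any $n$-chain by at most $r^{-n-1}$ when $r\leq1$.

For (iii), we translate and dilate so that $p=0$ and $\varepsilon\rho=1$. We take for $R$ the Euclidean cone over $S$ with vertex $0$, which lies in $B_{C/\varepsilon}$. The chain $Q$ then uses at most $C(n,\varepsilon)$ simplices. Each has a coefficient of norm at most $1$, so $\MM(F)\leq Cm+C(n,\varepsilon)$. Scaling back gives (iii).
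\end{proof}

\end{document}
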